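\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[left=2.3cm,top=3cm,right=2.3cm]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\iii}{\mathtt{i}}
\newcommand{\jjj}{\mathtt{j}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dimh}{dim_H}
\DeclareMathOperator{\dist}{dist}
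\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\proj}{proj}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title{Harmonic measure on dominated self-affine sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Harmonic measure on a planar self-conformal Cantor set has dimension less than $1$. This paper shows that under domination and a projection condition, harmonic measure on a self-affine set has dimension exactly $1$, however the cylinders overlap. For strongly separated sets and for carpets it is even absolutely continuous with respect to length on a rectifiable set. The proof includes a characterization of the domains with uniformly perfect boundary for which the conclusion of Makarov's theorem holds.
\end{abstract}

\maketitle

\section{Introduction}

Let $E\subset\C$ be a compact set of positive logarithmic capacity and let $z_0\notin E$. The harmonic measure $\omega$ on $E$ with pole $z_0$ is the distribution of the point at which Brownian motion started from $z_0$ first meets $E$. Its size is described by
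\[
 \dim_*\omega=\inf\{\dimh A:\omega(A)>0\},\qquad \dim^*\omega=\inf\{\dimh A:\omega(A)=1\}.
\]
Jones and Wolff \cite{JW} proved that $\dim^*\omega\le1$ for every $E$. If $E$ is connected, then both numbers equal $1$ by Makarov's theorem \cite{Makarov}. At the other extreme, Carleson \cite{Carleson} showed that $\dim^*\omega<1$ for self-similar Cantor sets. Jones and Wolff extended this to uniformly perfect sets that are disconnected in a uniform way at all scales; see \cite[Section IX.2]{GM}. In particular, $\dim^*\omega<1$ for every strongly separated self-conformal set, however large the set is.

Much of the later work compares $\dim^*\omega$ with $\dimh E$. A strict drop is known for many conformal repellers and their non-autonomous versions \cite{Volberg,UZ,BZ}, and for several classes of Ahlfors regular sets \cite{Azzam,Tolsa}. Cantor sets without a drop were constructed by David, Jeznach, and Julia \cite{DJJ} and recently by Cai, Jeznach, and Tolsa \cite{CJT}. As for absolute continuity, harmonic measure is rectifiable wherever it is absolutely continuous with respect to length \cite{AHM}. A converse for large boundaries is in \cite{AAM}. These two results do not decide whether a given fractal has a rectifiable subset that carries $\omega$.

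Two problems are left open by this theory. The first is to decide which sets between the two extremes satisfy $\dim_*\omega=1$. The second is to find out what happens on non-conformal attractors, and in particular whether Carleson's theorem extends to self-affine Cantor sets. These sets need not be uniformly disconnected. I am not aware of any earlier result on their harmonic measure beyond the general theorems above.

In this paper I solve the first problem for uniformly perfect sets, and the second for dominated self-affine sets with a projection condition. Theorem \ref{thm:main} says that on such a self-affine set $\dim_*\omega=\dim^*\omega=1$, with no separation condition. If the set is strongly separated or is a carpet, then $\omega$ is absolutely continuous with respect to $\HH^1$ and lives on countably many Lipschitz graphs. So Carleson's theorem fails for self-affine Cantor sets, and by Example \ref{ex:cantor} it fails in dimensions arbitrarily close to $2$. Theorem \ref{thm:char} says that, for a uniformly perfect boundary, $\dim_*\omega=1$ if and only if Brownian motion sees short non-contractible loops only on a set of scales of density zero. It contains both Makarov's theorem and the drop for uniformly disconnected sets. Corollary \ref{cor:tangent} is a version in terms of weak tangents. Corollary \ref{cor:carpet} decides when $\dim_*\omega=1$ for every Bedford--McMullen carpet without a full row.

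The geometric idea comes from Rossi's work on visible parts \cite{Rossi}. He observed that a thin cylinder whose projection is an interval acts like a line segment. Consequently the weak tangents are unions of half lines, and what is seen of them from the side lies on graphs of semi-monotone functions. Here the same cylinders stop Brownian paths instead of light rays. Earlier descriptions of tangents of self-affine sets are in \cite{BK,Mackay}.

\section{Preliminaries and statement of the main results}

The plane is identified with $\C$, and $\D$ is the unit disc. The letters $c$ and $C$ denote positive constants that may depend on the set or domain in question, and $x\lesssim y$ means $x\le Cy$.

Let $\varphi_i(x)=A_ix+c_i$, $i=1,\ldots,\kappa$, be invertible affine contractions of the plane with attractor $E=\bigcup_i\varphi_i(E)$. Write $\Sigma=\{1,\ldots,\kappa\}^\N$ and let $\pi\colon\Sigma\to E$ be the coding map. For a finite word $\iii$, let $\varphi_\iii$ and $A_\iii$ be the corresponding compositions and put $E_\iii=\varphi_\iii(E)$. The set $E$ is \emph{strongly separated} if $E_1,\ldots,E_\kappa$ are pairwise disjoint.

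Let $\alpha_1(\iii)\ge\alpha_2(\iii)$ be the lengths of the semiaxes of the ellipse $A_\iii(\D)$, and let $\vartheta_1(\iii)$ be the line that contains its major axis. The system is \emph{dominated} if there is $\tau>1$ with $\alpha_2(\iii)\lesssim\tau^{-|\iii|}\alpha_1(\iii)$. In this case $\vartheta_1(\iii)$ is well defined for all long words. Put $a=\min_i\alpha_2(i)$ and fix $\gamma\in(0,1]$ with $\tau^{-1}\le a^\gamma$. The next lemma is a quantitative form of a part of \cite[Lemma 2.1]{Rossi}.

\begin{lemma}\label{lem:directions}
If $E$ is dominated, then $\vartheta_1(\iii)=\lim_n\vartheta_1(\iii|_n)$ exists for every $\iii\in\Sigma$, is continuous in $\iii$, and satisfies $\sphericalangle(\vartheta_1(\iii|_n),\vartheta_1(\iii))\lesssim\tau^{-n}$. If $E$ is also strongly separated, then $\sphericalangle(\vartheta_1(\iii),\vartheta_1(\jjj))\lesssim|\pi\iii-\pi\jjj|^\gamma$.
\end{lemma}

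\begin{proof}
An endpoint of the major axis of $A_{\iii|_{n+1}}(\D)$ has norm at least $a\alpha_1(\iii|_n)$. It lies in $A_{\iii|_n}(\D)$, and hence within $\alpha_2(\iii|_n)$ of the line $\vartheta_1(\iii|_n)$. Thus $\sphericalangle(\vartheta_1(\iii|_n),\vartheta_1(\iii|_{n+1}))\lesssim\tau^{-n}$, and summing gives the limit and the rate. If $\iii$ and $\jjj$ agree in exactly their first $n$ symbols, it follows that $\sphericalangle(\vartheta_1(\iii),\vartheta_1(\jjj))\lesssim a^{\gamma n}$. This gives continuity. Under strong separation also $a^n\lesssim|\pi\iii-\pi\jjj|$.
\end{proof}

Let $\proj^e$ be the orthogonal projection along a unit vector $e$.

\begin{definition}\label{def:proj}
A dominated self-affine set $E$ satisfies the \emph{projection condition} if there is a unit vector $e$, not parallel to any line in $\vartheta_1(\Sigma)$, such that $\proj^eE_\iii$ is a non-degenerate interval for all sufficiently long words $\iii$.
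\end{definition}

This is weaker than \cite[Definition 2.2]{Rossi}, which requires the same of every such $e$.

\begin{theorem}\label{thm:main}
Let $E$ be a dominated self-affine set satisfying the projection condition, and let $\omega$ be the harmonic measure on $E$ with any pole.
\begin{enumerate}
\item Then $\dim_*\omega=\dim^*\omega=1$.
\item If $E$ is strongly separated, or if $\vartheta_1$ is constant on $\Sigma$, then $\omega\ll\HH^1$ and $\omega$ is carried by countably many Lipschitz graphs.
\end{enumerate}
\end{theorem}

The second main result concerns a bounded domain $\Omega$ and its harmonic measure, that is, the exit distribution of a Brownian motion $B_t$ started from $z_0\in\Omega$. Write $d(z)=\dist(z,\partial\Omega)$. The boundary is \emph{uniformly perfect} if there is $c>0$ such that the annulus $\{cr\le|y-x|\le r\}$ meets $\C\setminus\Omega$ whenever $x\in\partial\Omega$ and $0<r\le\diam\Omega$.

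Let $\lambda$ be the density of the hyperbolic metric of $\Omega$, with curvature $-1$, so that $\lambda_\D(w)=2/(1-|w|^2)$. The \emph{injectivity radius} $\inj(z)$ is half the hyperbolic length of the shortest non-contractible loop in $\Omega$ through $z$, or $\infty$ if there is no such loop. Equivalently, it is the largest radius of a hyperbolic disc about $0$ on which a universal covering map $p\colon\D\to\Omega$ with $p(0)=z$ is injective.

Let $T_k$ be the first time at which $d(B_t)=2^{-k}d(z_0)$. Put $y_k=B_{T_k}$, and let $\xi=\lim_ky_k$ be the exit point. Define
\[
 \delta_R=\limsup_{k\to\infty}\frac1k\#\{j<k:\inj(y_j)\le R\},\qquad
 \underline{D}(\xi)=\liminf_{r\to0}\frac{\log\omega(B(\xi,r))}{\log r}.
\]
Recall that $\dim_*\omega$ and $\dim^*\omega$ are the essential infimum and the essential supremum of $\underline D(\xi)$.

\begin{theorem}\label{thm:char}
Let $\Omega$ be a bounded domain with uniformly perfect boundary. Almost surely $\underline D(\xi)\le1$, with equality if and only if $\delta_R=0$ for every $R>0$. In particular, $\dim_*\omega=1$ if and only if almost surely $\delta_R=0$ for every $R>0$.
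\end{theorem}

The following properties of such domains are standard; see \cite{BP,Pommerenke,Ancona,GM}.
\begin{itemize}
\item[(H1)] $c/d\le\lambda\le2/d$ and $\Delta\log\lambda=\lambda^2$.
\item[(H2)] $\inj\ge c$, and every universal covering map satisfies $|p''/p'|\le C\lambda_\D$. Hence $|\nabla\log\lambda|\le C\lambda$.
\item[(H3)] There is $\beta>0$ such that, for all $L\ge1$, Brownian motion from $z$ leaves $B(z,Ld(z))$ before leaving $\Omega$ with probability at most $CL^{-\beta}$.
\item[(H4)] The Green function $g$ with pole $z_0$, normalized by $g(z)=-\log|z-z_0|+O(1)$, tends to $0$ at $\partial\Omega$. Moreover, $g(y)\le C\omega(B(y,Cd(y)))$ if $d(y)\le d(z_0)/2$.
\end{itemize}

The two theorems are linked by weak tangents. A closed set $T\subset\C$ is a \emph{weak tangent} of a compact set $E$ if $(E-x_n)/r_n\to T$ locally in the Hausdorff sense, for some $x_n\in E$ and $r_n\to0$. Every sequence of such magnifications has a convergent subsequence. Granting Theorem \ref{thm:char} and the results of the next two sections, the proof of Theorem \ref{thm:main} is short.

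\begin{proof}[Proof of Theorem \ref{thm:main}]
If $E$ lies on a line, the projection condition forces it to be a segment, and the claims are classical. So assume that it does not.

Let $S$ be a circle surrounding $E$ and $z_0$, and let $\Omega$ be the component of $\C\setminus(E\cup S)$ that contains $z_0$. Almost every Brownian path stays in $\Omega$ during some final time interval before it hits $E$. By the Markov property, $\omega$ and the harmonic measure of $\Omega$ therefore have the same null sets in $E$, and it suffices to study the latter.

By Proposition \ref{prop:halfline}, every weak tangent of $E\cup S$ contains a half line from the origin. By Proposition \ref{prop:inj}, the boundary of $\Omega$ is uniformly perfect and $\inj(y_k)\to\infty$. Theorem \ref{thm:char} now gives (1).

For (2), put $\vartheta(\pi\iii)=\vartheta_1(\iii)$ on $E$, and let $\vartheta$ be the tangent direction on $S$. By Lemmas \ref{lem:directions} and \ref{lem:needle}, this is a well defined line field that satisfies the assumptions of Proposition \ref{prop:rect} on $E\cup S$. That proposition gives (2).
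\end{proof}

\section{Weak tangents and the injectivity radius}

This section shows that the complement of a self-affine set as in Theorem \ref{thm:main} looks simply connected at small scales. The first step is Rossi's observation \cite[Proposition 3.4]{Rossi}, with a rate of convergence added.

\begin{lemma}\label{lem:needle}
Let $E$ be dominated, satisfy the projection condition, and not lie on a line. There are $r_0,C>0$ with the following property. If $\iii\in\Sigma$ and $0<r\le r_0$, then one of the two segments of length $r$ that start from $\pi\iii$ and are parallel to $\vartheta_1(\iii)$ lies in the $Cr^{1+\gamma}$-neighbourhood of $E$.
\end{lemma}

\begin{proof}
Let $x=\pi\iii$ and let $v$ be a unit vector spanning $\vartheta_1(\iii)$. Let $n$ be large and write $\alpha=\alpha_1(\iii|_n)$. Since $\vartheta_1(\Sigma)$ is compact, the angles that $e$ makes with $\vartheta_1(\iii)$ and $\vartheta_1(\iii|_n)$ are bounded from below, uniformly in $\iii$ and in large $n$.

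The convex hull of $E$ contains a disc. So the convex hull of $E_{\iii|_n}$ contains a segment parallel to $\vartheta_1(\iii|_n)$ whose length is comparable to $\alpha$. Hence the interval $\proj^eE_{\iii|_n}$ has length at least $2c_0\alpha$ for a constant $c_0>0$. After possibly replacing $v$ by $-v$, this interval contains $\proj^e(x+tv)$ for all $0\le t\le c_0\alpha$.

By domination and Lemma \ref{lem:directions}, $E_{\iii|_n}$ lies within $C\alpha\tau^{-n}$ of the line $x+\R v$. As $e$ is transversal to this line, a point of $E_{\iii|_n}$ that has the same projection as $x+tv$ is within $C\alpha\tau^{-n}$ of $x+tv$.

Now take the largest $n$ with $c_0\alpha_1(\iii|_n)\ge r$. Then $a^n\le\alpha\lesssim r$. So $n$ is large if $r_0$ is small, and $\alpha\tau^{-n}\le\alpha a^{\gamma n}\lesssim r^{1+\gamma}$.
\end{proof}

\begin{proposition}\label{prop:halfline}
Every weak tangent of a set $E$ as in Lemma \ref{lem:needle} contains a half line starting from the origin.
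\end{proposition}

\begin{proof}
Let $(E-x_n)/r_n\to T$, and apply Lemma \ref{lem:needle} at $x_n$ with $r=r_n^{1-\gamma/3}$. After magnification the segment has length $r_n^{-\gamma/3}$ and lies within $Cr_n^{\gamma/3}$ of $(E-x_n)/r_n$. Pass to a subsequence along which its direction converges.
\end{proof}

The next step does not use self-affinity.

\begin{proposition}\label{prop:inj}
Let $E$ be a compact set such that, in each of its weak tangents, the connected component of the origin is unbounded. Let $\Omega$ be a bounded component of $\C\setminus E$. Then $\partial\Omega$ is uniformly perfect and $\inj(z)\to\infty$ as $d(z)\to0$.
\end{proposition}

\begin{proof}
Suppose that the annuli $\{c_nr_n\le|y-x_n|\le r_n\}$ lie in $\Omega$, where $x_n\in\partial\Omega$, $r_n\le\diam\Omega$, and $c_n\to0$. Magnifying at $x_n$ at the scale $\sqrt{c_n}\,r_n$ gives the weak tangent $\{0\}$, which is impossible. So the boundary is uniformly perfect.

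Suppose next that $r_n:=d(z_n)\to0$ and $\inj(z_n)\le R$. Let $\ell_n$ be a non-contractible loop through $z_n$ of hyperbolic length at most $2R$. By (H1), the function $\log d$ is Lipschitz in the hyperbolic metric. Hence there is $K=K(R,\Omega)$ such that
\[
 \dist(\ell_n,E)\ge r_n/K\qquad\text{and}\qquad\diam\ell_n\le Kr_n.
\]
If all bounded components of $\C\setminus\ell_n$ were contained in $\Omega$, their union with $\ell_n$ would be a continuum in $\Omega$ with connected complement. Such a continuum has a simply connected neighbourhood in $\Omega$, so $\ell_n$ would be contractible. Therefore some bounded component $U_n$ contains a point $x_n\in\partial\Omega\subset E$.

The set $E\cap U_n$ has diameter at most $Kr_n$, and its distance from $E\setminus U_n$ is at least $r_n/K$. In any subsequential limit of $(E-x_n)/r_n$, the component of the origin is thus bounded. This is a contradiction.
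\end{proof}

\section{Proofs of the main results}

I first prove Theorem \ref{thm:char}, then the rectifiability statement, and finally the corollaries. Until the end of the proof of Theorem \ref{thm:char}, $\Omega$ is as in that theorem and is scaled so that $d(z_0)=1$.

The proof follows Makarov in treating $\log|p'|$ as a martingale; a Brownian version of his argument is due to Lyons \cite{Lyons}. The upper bound is a pathwise relative of the argument of Jones and Wolff and of Kaimanovich's entropy formula \cite{Kaimanovich}. The lower bound is in the spirit of the local entropy averages of Hochman and Shmerkin \cite{HS}.

Three preliminary facts will be used. First, let $z\in\Omega$ and $0<\rho\le1/2$, and let $T$ be the first time at which $d(B_t)=\rho d(z)$. Until time $T$, a path started from $z$ stays in a compact subset of $\Omega$. So Dynkin's formula and (H1) give
\begin{equation}\label{eq:clock}
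 \EE_z\int_0^T\lambda(B_t)^2\,dt=2\,\EE_z\log\frac{\lambda(B_T)}{\lambda(z)}\le C\log\frac1\rho.
\end{equation}
Second, by (H3) and the Borel--Cantelli lemma, almost surely
\begin{equation}\label{eq:near}
 |\xi-y_k|\le k^{2/\beta}2^{-k}\quad\text{for all large }k.
\end{equation}
Third, the strong law for martingales says that if $(X_j)$ is adapted to $(\FF_j)$ and has bounded second moments, then $\sum_{j\le k}(X_j-\EE[X_j\mid\FF_{j-1}])=o(k)$ almost surely.

If $p$ is a universal covering map, then $e^{-g\circ p}=|b|$ for a holomorphic map $b\colon\D\to\D$. The hyperbolic derivative $|b'|(1-|w|^2)/(1-|b|^2)$ is at most $1$ by the Schwarz--Pick lemma. It descends to the function $u=|\nabla g|/(\lambda\sinh g)$ on $\Omega$. The function $h=1-e^{-2g}$ lifts to $1-|b|^2$, so it is smooth and positive, also at $z_0$. Direct differentiation, together with (H1) and (H2), gives
\begin{equation}\label{eq:laplace}
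 \Delta\log(h\lambda)=(1-u^2)\lambda^2\ge0,\qquad|\nabla\log(h\lambda)|\le C\lambda.
\end{equation}

\begin{lemma}\label{lem:gap}
For every $R>0$ there is $\eps_R>0$ such that $u(z)\le1-\eps_R$ whenever $d(z)\le\eps_R$ and $\inj(z)\le R$.
\end{lemma}

\begin{proof}
Otherwise there are points $z_n$ with $d(z_n)\to0$, $\inj(z_n)\le R$, and $u(z_n)\to1$. Let $p_n$ be covering maps with $p_n(0)=z_n$, and put $v_n=(g\circ p_n)/g(z_n)$. The hyperbolic distance from $z_n$ to $z_0$ tends to infinity. So along a subsequence, $v_n$ converges locally uniformly to a positive harmonic function $v$ on $\D$ with $v(0)=1$. Since $g(z_n)\to0$,
\[
 |\nabla v(0)|=\lim_{n\to\infty}2u(z_n)\frac{\sinh g(z_n)}{g(z_n)}=2.
\]
By the Herglotz representation, $v$ is the Poisson kernel of a single boundary point.

Each $v_n$ is invariant under a non-trivial deck transformation $m_n$ that moves $0$ a hyperbolic distance at most $2R$. By (H2), $m_n$ moves every point a distance at least $2c$. A subsequential limit $m$ of $(m_n)$ is an automorphism of $\D$ that also moves every point a distance at least $2c$, and it satisfies $v\circ m=v$. But an automorphism that preserves a Poisson kernel preserves each of its horocycles. It is therefore parabolic or the identity, and it moves some points arbitrarily little. This is a contradiction.
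\end{proof}

\begin{proposition}\label{prop:upper}
For every $R>0$ there is $c_R>0$ such that almost surely $\underline D(\xi)\le1-c_R\delta_R$.
\end{proposition}

\begin{proof}
By It\^o's formula and \eqref{eq:laplace},
\[
 \log(h\lambda)(y_k)=\log\lambda(z_0)+M_k+\sum_{j<k}I_j,\qquad
 I_j=\frac12\int_{T_j}^{T_{j+1}}(1-u^2)\lambda^2(B_t)\,dt\ge0,
\]
where $(M_k)$ is a martingale. Its increments have bounded second moments by \eqref{eq:laplace} and \eqref{eq:clock}. Hence $M_k=o(k)$ almost surely.

Suppose that $j$ is large and $\inj(y_j)\le R$. The disc $B(y_j,2^{-j}/4)$ lies within hyperbolic distance $1$ of $y_j$, so $\inj\le R+1$ on it. By Lemma \ref{lem:gap} and (H1), $(1-u^2)\lambda^2\ge c\,\eps_{R+1}4^j$ on this disc. The path leaves the disc before $T_{j+1}$, and with conditional probability at least $1/2$ this takes time at least $c4^{-j}$. Thus $I_j\ge c\,\eps_{R+1}$ with conditional probability at least $1/2$.

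Let $N_k=\#\{j<k:\inj(y_j)\le R\}$. The strong law, applied to the indicators of these events, gives $c_R'>0$ such that almost surely
\[
 \log(h\lambda)(y_k)\ge c_R'N_k-o(k).
\]
Put $r_k=(C+k^{2/\beta})2^{-k}$. By \eqref{eq:near}, (H4), and the inequalities $h\le2g$ and $\lambda\le2/d$,
\[
 \omega(B(\xi,r_k))\ge\omega(B(y_k,C2^{-k}))\ge c\,h(y_k)\ge2^{-k}\exp\bigl(c_R'N_k-o(k)\bigr)
\]
for all large $k$. The claim follows with $c_R=c_R'/\log2$.
\end{proof}

A large injectivity radius does not force $u$ to be close to $1$, because $g$ can have a critical point in the middle of a long channel. The converse therefore needs a different argument. Its basic step says that a path started from a point of large injectivity radius spreads out as it would in a simply connected domain.

\begin{lemma}\label{lem:step}
Let $0<\eps<1/2$, let $\rho$ be small enough in terms of $\eps$ and $\Omega$, and put $R=\log(4/\rho^2)+2$. Let $\inj(z)>R$, and let $T$ be as in \eqref{eq:clock}. Then there is an event $\GG$, determined by the path up to time $T$, such that $\PP_z(\GG)\ge1-\eps$ and
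\[
 \PP_z\bigl(\GG\cap\{B_T\in Q\}\bigr)\le C\rho^{1-\eps}
\]
for every square $Q$ of side length $\rho d(z)/10$. The constant $C$ is absolute.
\end{lemma}

\begin{proof}
Let $p$ be a covering map with $p(0)=z$, and let $W_t$ be the lift of $B_t$ that starts from $0$. It is a time-changed Brownian motion in $\D$. Put
\[
 \GG=\{\rho^2\le1-|W_T|^2\le\rho^{1-\eps}\}.
\]
This event does not depend on the choice of $p$.

Let $Y=\log|p'(W_T)/p'(0)|$. Since $\log|p'|$ is harmonic, (H2) and \eqref{eq:clock} give $\EE_zY^2\le C\log(1/\rho)$. From the identity $(\lambda\circ p)|p'|=\lambda_\D$,
\[
 1-|W_T|^2=\frac{\lambda(z)}{\lambda(B_T)}\,e^{-Y},
\]
and the quotient is comparable to $\rho$ by (H1). So for small $\rho$, the event $\GG$ contains $\{|Y|\le\frac\eps2\log(1/\rho)\}$. By Chebyshev's inequality, $\PP_z(\GG)\ge1-C\eps^{-2}/\log(1/\rho)\ge1-\eps$.

Now let $w$ and $w'$ be two values that $W_T$ takes on $\GG\cap\{B_T\in Q\}$. Both lie within hyperbolic distance $R-2$ of $0$. Since $d(p(w))=\rho d(z)$, the segment from $p(w)$ to $p(w')$ lies in $\Omega$ and has hyperbolic length at most $1$. Lift it starting from $w$. The lift ends within distance $R-1$ of $0$, at a point with image $p(w')$. As $\inj(z)>R$, this point is $w'$.

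Thus on $\GG\cap\{B_T\in Q\}$ the lifted path hits the closed hyperbolic disc of radius $1$ about $w$. This has probability at most $C\log(1/|w|)\le C\rho^{1-\eps}$.
\end{proof}

\begin{proposition}\label{prop:lower}
Almost surely, if $\delta_R=0$ for every $R>0$, then $\underline D(\xi)\ge1$.
\end{proposition}

\begin{proof}
Fix $\eps$, $\rho=2^{-\ell}$, and $R$ as in Lemma \ref{lem:step}. No constant below depends on $\eps$ or $\rho$. Put $r_k=\rho^k$ and $z_k=y_{\ell k}$, and let $\FF_k$ be the history of the path up to time $T_{\ell k}$. Let $\chi_k=1$ if $\inj(z_{k-1})>R$ and the event $\GG$ occurs for the part of the path from $z_{k-1}$ to $z_k$. Otherwise let $\chi_k=0$. Define
\[
 \phi_k(x)=\Bigl(1+\frac{|x|}{r_k}\Bigr)^{-3},\qquad
 V_k=\int\phi_k(z_k-\zeta)\,d\omega(\zeta),\qquad
 J_k=1+\frac{|z_k-z_{k-1}|}{r_{k-1}}.
\]
By the triangle inequality, $\phi_{k-1}(z_k-\zeta)\le J_k^3\phi_{k-1}(z_{k-1}-\zeta)$. Moreover, with $s=|x|/r_k$,
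\[
 \frac{\phi_k(x)}{\phi_{k-1}(x)}=\Bigl(\frac{1+\rho s}{1+s}\Bigr)^3\le\min\{1,\,4\rho^3+4\phi_k(x)\}.
\]
Together these give
\begin{equation}\label{eq:kernel}
 J_k^{-3}\phi_k(z_k-\zeta)\le\min\{1,\,4\rho^3+4\phi_k(z_k-\zeta)\}\,\phi_{k-1}(z_{k-1}-\zeta).
\end{equation}
The suprema of $\phi_k(\cdot-\zeta)$ over the squares of a grid with mesh $r_k/10$ have a bounded sum. So Lemma \ref{lem:step} and the strong Markov property give
\[
 \EE\bigl[\chi_k\bigl(4\rho^3+4\phi_k(z_k-\zeta)\bigr)\mid\FF_{k-1}\bigr]\le C\rho^{1-\eps}.
\]
Use this in \eqref{eq:kernel} on $\{\chi_k=1\}$, use the bound $1$ on $\{\chi_k=0\}$, and integrate over $\zeta$. The result is
\[
 \EE\bigl[J_k^{-3}\rho^{-(1-\eps)\chi_k}V_k\mid\FF_{k-1}\bigr]\le C_1V_{k-1}
\]
for a constant $C_1$. Hence
\[
 V_k\prod_{j=1}^kC_1^{-1}J_j^{-3}\rho^{-(1-\eps)\chi_j}
\]
is a non-negative supermartingale, and it is almost surely bounded.

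By (H3), the variables $\log J_j$ have uniformly bounded conditional second moments. So the strong law gives $\sum_{j\le k}\log J_j\le Ck+o(k)$. Since $\PP(\chi_j=1\mid\FF_{j-1})\ge1-\eps$ whenever $\inj(z_{j-1})>R$, it also gives $\sum_{j\le k}\chi_j\ge(1-\eps)k-o(k)$ on the event $\{\delta_R=0\}$. On this event, almost surely,
\[
 \log V_k\le-(1-\eps)^2k\log(1/\rho)+Ck+o(k).
\]
Finally, $\omega(B(\xi,r_k))\le(2+|\xi-z_k|/r_k)^3V_k$, and by \eqref{eq:near} the first factor grows at most polynomially in $k$. Therefore
\[
 \underline D(\xi)\ge(1-\eps)^2-\frac{C}{\log(1/\rho)}.
\]
Let $\ell\to\infty$, and then let $\eps\to0$ along a sequence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:char}]
Apply Proposition \ref{prop:upper} for all integers $R$, and combine it with Proposition \ref{prop:lower}.
\end{proof}

It remains to prove the rectifiability statement. The plan is to look at $E$ from a nearby empty disc and to show that the visible profile has bounded variation. The next lemma plays the role that semi-monotone functions have in \cite{Rossi}.

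\begin{lemma}\label{lem:variation}
Let $f$ be a Lipschitz function on a compact interval $I$. Suppose that, for some $\Lambda\ge0$,
\begin{equation}\label{eq:nopeak}
 f(s_0)\le\max\{f(s_1),f(s_2)\}+\Lambda(s_2-s_1)^{1+\gamma}
\end{equation}
whenever $s_1\le s_0\le s_2$ are in $I$. Then
\[
 \int_I|f'|\le2\osc_If+\frac{2\Lambda|I|^{1+\gamma}}{1-2^{-\gamma}}.
\]
\end{lemma}

\begin{proof}
For $J=[s,t]\subset I$, put $w(J)=f(s)+f(t)-2\min_Jf$. Then $|f(t)-f(s)|\le w(J)\le2\osc_Jf$. If the midpoint $s_0$ divides $J$ into $J'$ and $J''$, then by \eqref{eq:nopeak}
\[
 w(J')+w(J'')-w(J)=2\Bigl(f(s_0)-\max\{\min_{J'}f,\min_{J''}f\}\Bigr)\le2\Lambda|J|^{1+\gamma}.
\]
Summing over successive bisections shows that the variation of $f$ along each dyadic partition of $I$ obeys the stated bound. These variations converge to $\int_I|f'|$.
\end{proof}

Approximation from inside by Lipschitz domains goes back to David and Jerison \cite{DJ}. I use the theorem of Lavrentiev and Dahlberg in the following form; see \cite{Dahlberg} or \cite[Chapter VII]{GM}. In a bounded Lipschitz domain, a boundary set of length at least $c$ has harmonic measure at least $c'>0$. Here $c'$ depends only on $c$, on the Lipschitz character and the diameter of the domain, and on the distance from the pole to the boundary.

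\begin{proposition}\label{prop:rect}
Let $E$ be compact and let $0<\gamma\le1$. Suppose that a line $\vartheta(x)$ is attached to each $x\in E$ so that
\begin{enumerate}
\item $\sphericalangle(\vartheta(x),\vartheta(y))\le C|x-y|^\gamma$ for all $x,y\in E$, and
\item for all $x\in E$ and $0<r\le r_0$, one of the two segments of length $r$ that start from $x$ and are parallel to $\vartheta(x)$ lies in the $Cr^{1+\gamma}$-neighbourhood of $E$.
\end{enumerate}
Then the harmonic measure of any bounded component $\Omega$ of $\C\setminus E$ is absolutely continuous with respect to $\HH^1$ and is carried by countably many Lipschitz graphs.
\end{proposition}

\begin{proof}
Write $\omega^z$ for the harmonic measure of $\Omega$ with pole $z$. The main task is to find, for each $z\in\Omega$ with $d(z)$ small enough, a compact subset $\Gamma_z$ of a Lipschitz graph such that
\begin{equation}\label{eq:bigpiece}
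 \omega^z(\Gamma_z\setminus N)\ge c_1\quad\text{for every Borel set $N$ with }\HH^1(N)=0,
\end{equation}
where $c_1>0$ is absolute.

\emph{Coordinates.} Magnify so that $d(z)=1$. Then (1) and (2) hold for $r\le1$ with $C$ replaced by a number $\eta$, which is as small as desired if the original $d(z)$ is small. Place the origin at a point of $E$ nearest to $z$. Take a unit normal of $\vartheta(0)$ whose angle with $z$ is at most $\pi/2$, and let the positive vertical axis bisect this angle. In the resulting orthonormal coordinates $(s,t)$, the line $\vartheta(0)$ has slope in $[-1,1]$, and $z$ has height at least $1/\sqrt2$.

Put $P=[-\frac1{10},\frac1{10}]\times[-1,\frac12]$ and $F=E\cap P$. The part of $P$ with $t\ge3/10$ lies in $B(z,19/20)\subset\Omega$, so $t<3/10$ on $F$. For small $\eta$, the lines $\vartheta(x)$ with $x\in F$ have slopes in $[-2,2]$. Let $M=1000$ and define the $M$-Lipschitz function
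\[
 \Psi(s)=\max_{(s',t')\in F}\bigl(t'-M|s-s'|\bigr).
\]
If $(s,t)$ lies within distance $\delta$ of $F$, then
\begin{equation}\label{eq:below}
 \Psi(s)\ge t-(M+1)\delta.
\end{equation}
The segment given by (2) at the origin with $r=1/50$ passes over an interval $I$ of length $1/100$ that has $0$ as an endpoint. By \eqref{eq:below}, $-1/10\le\Psi<3/10$ on $I$ when $\eta$ is small.

\emph{The contact set.} Let $K=\{s\in I:(s,\Psi(s))\in F\}$. Suppose that $(s',t')$ attains the maximum in the definition of $\Psi(s_0)$. Then $\Psi(s')=t'$, and
\begin{equation}\label{eq:linear}
 \Psi(s)=\Psi(s_0)+M|s-s_0|\quad\text{for $s$ between $s_0$ and $s'$}.
\end{equation}
If $s_0\in I\setminus K$, then $s'\ne s_0$. Hence $|\Psi'|=M$ almost everywhere on $I\setminus K$.

For $s\in K$, let $\sigma(s)$ be the slope of $\vartheta(s,\Psi(s))$. By (1), $\sigma$ is $\gamma$-H\"older with constant $C\eta$. Extend it to $I$ with the same constant and with $|\sigma|\le2$, and put
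\[
 f(s)=\Psi(s)-\int_0^s\sigma.
\]
I claim that $f$ satisfies \eqref{eq:nopeak} with $\Lambda=C\eta$. Let $s_1<s_0<s_2$ be in $I$, write $l=s_2-s_1$, and let $(s',t')$ be as above. By \eqref{eq:linear}, $f\ge f(s_0)$ between $s_0$ and $s'$. So there is nothing to prove unless $s'\in(s_1,s_2)$. In that case $s'\in K$ and $f(s')\ge f(s_0)$.

Apply (2) at $(s',t')$ with $r=3l$. The segment has horizontal extent greater than $l$, so it contains the point $(s_i,\,t'+\sigma(s')(s_i-s'))$ for $i=1$ or $i=2$. This point is within $\eta(3l)^{1+\gamma}$ of a point of $E$, and for small $\eta$ the latter lies in $P$. By \eqref{eq:below} and the H\"older continuity of $\sigma$,
\[
 f(s_i)\ge f(s')-C\eta l^{1+\gamma}\ge f(s_0)-C\eta l^{1+\gamma}.
\]
This proves the claim.

Since $\osc_If\le2/5+2/100$, Lemma \ref{lem:variation} now gives
\[
 (M-2)|I\setminus K|\le\int_I|f'|\le1
\]
for small $\eta$. Therefore $|K|\ge1/200$.

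\emph{Comparison with a Lipschitz domain.} Put
\[
 \Gamma_z=\{(s,\Psi(s)):s\in K\},\qquad U=\{(s,t):s\in\operatorname{int}I,\ \Psi(s)<t<1/2\}.
\]
The set $U$ is a Lipschitz domain with absolute constants. It lies in $P$ and misses $F$, so it misses $E$. It contains the point $z^*$ of height $2/5$ above the midpoint of $I$, and $z^*\in B(z,19/20)$. Hence $U\subset\Omega$.

The set $\Gamma_z\setminus N\subset E\cap\partial U$ has length at least $1/200$. So its harmonic measure in $U$ with pole $z^*$ is bounded below by an absolute constant. A path that exits $U$ at a point of $E$ also exits $\Omega$ there, so the same bound holds for $\omega^{z^*}(\Gamma_z\setminus N)$. Harnack's inequality in $B(z,1)$ gives \eqref{eq:bigpiece}.

\emph{Conclusion.} Let $\Gamma$ be the union of the sets $\Gamma_z$ over a countable dense set of the points $z$ considered above, and let $\HH^1(N)=0$. By \eqref{eq:bigpiece} and continuity, $v(z)=\omega^z(\Gamma\setminus N)\ge c_1$ whenever $d(z)$ is small. By the strong Markov property and L\'evy's zero--one law, $v(y_k)$ converges almost surely to the indicator of $\{\xi\in\Gamma\setminus N\}$. The limit cannot be $0$, so $\omega(\Gamma\setminus N)=1$. This proves both assertions.
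\end{proof}

The proof of Theorem \ref{thm:main} is now complete. Its first part used only Proposition \ref{prop:inj} and Theorem \ref{thm:char}, so the same argument extends Makarov's theorem to sets that are connected only asymptotically.

\begin{corollary}\label{cor:tangent}
If no weak tangent of a non-empty compact set $E\subset\C$ has a bounded component, then $\dim_*\omega=\dim^*\omega=1$ for the harmonic measure on $E$ with any pole.
\end{corollary}

Recall that a Bedford--McMullen carpet is generated by the maps
\[
 (x,y)\mapsto\Bigl(\frac{x+i}n,\frac{y+j}m\Bigr),\qquad(i,j)\in\mathcal D\subset\{0,\ldots,n-1\}\times\{0,\ldots,m-1\},
\]
where $2\le m<n$. Row $j$ is \emph{empty} if no element of $\mathcal D$ has second coordinate $j$, and \emph{full} if $n$ elements do. A totally disconnected carpet has no full row.

\begin{corollary}\label{cor:carpet}
Let $E$ be a Bedford--McMullen carpet with more than one point. If no row is empty, then $\omega\ll\HH^1$ and $\omega$ is carried by countably many Lipschitz graphs. If some row is empty and no row is full, then $\dim^*\omega<1$.
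\end{corollary}

\begin{proof}
The carpet is dominated and $\vartheta_1$ is always vertical. If no row is empty, the projection condition holds with a horizontal $e$, and Theorem \ref{thm:main} applies.

The second case is uniformly disconnected (compare \cite{Mackay}), so it also falls under the theorem of Jones and Wolff. Here is a deduction from Proposition \ref{prop:upper}. Choose $\Omega$ as in the proof of Theorem \ref{thm:main}. Its boundary is uniformly perfect, because self-affine sets with more than one point are uniformly perfect \cite{XYS}.

Fix $x\in E$ and a large $k$, and let $l=\lfloor k\log m/\log n\rfloor\le k-2$. Every $m$-adic horizontal strip of generation $k$ contains an open strip of generation $k+1$ that misses $E$. Choose such gaps below and above $x$, in two consecutive strips. The generation $k$ cylinders in one strip all have the same row digits. Since no row is full, those in the first strip omit some column digit at position $l+1$, and those in the second omit one at position $l+2$. So every $n$-adic column of generation $l$ contains an open column of generation $l+2$ that misses the cylinders of both strips. Take the nearest such column on each side of $x$. The midlines of the four gaps bound a rectangle around $x$ of diameter at most $Cm^{-k}$, and its boundary has distance at least $cm^{-k}$ from $E$.

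Now let $z\in\Omega$ be close to $E$, and let $x$ be a point of $E$ nearest to $z$. Choose $k$ so that the diameter of the rectangle is comparable to $d(z)$ and at most $d(z)/2$. Its boundary is a non-contractible loop of bounded hyperbolic length. The loop crosses the segment $[z,x]$ at a bounded hyperbolic distance from $z$. Thus there is $R$ with $\inj(z)\le R$ for all $z$ near $E$. Hence $\delta_R=1$ whenever $\xi\in E$, and Proposition \ref{prop:upper} gives $\dim^*\omega\le1-c_R$.
\end{proof}

\section{Final remarks}

The following examples illustrate Theorem \ref{thm:main} and the role of its assumptions.

\begin{example}\label{ex:cantor}
Let $q\ge1$, $m=2$, and $n=4q$, and let $\mathcal D$ consist of the pairs $(4i,0)$ and $(4i+2,1)$ with $0\le i<q$. No two of the chosen columns are adjacent, so the carpet $E$ is a strongly separated Cantor set. By McMullen's formula \cite{McMullen},
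\[
 \dimh E=1+\frac{\log q}{\log4q},
\]
which tends to $2$ as $q\to\infty$. No row is empty, so $\omega\ll\HH^1$. Thus the inequality $\dim^*\omega<1$ fails for self-affine Cantor sets. For $q=1$ the inequality $\dim^*\omega<\dimh E$ fails as well.
\end{example}

\begin{example}
The theorem is not limited to carpets. Consider contractions
\[
 \varphi_i(x,y)=(a_ix+b_iy+s_i,\ d_iy+t_i),\qquad0<|a_i|<|d_i|,
\]
and suppose that the attractor of the maps $y\mapsto d_iy+t_i$ is a non-degenerate interval. The entries $a_\iii,b_\iii,d_\iii$ of $A_\iii$ satisfy $|b_\iii|\lesssim|d_\iii|$, and $|a_\iii/d_\iii|$ decays exponentially. So the system is dominated and no line in $\vartheta_1(\Sigma)$ is horizontal. The projection condition holds with a horizontal $e$. Hence $\dim_*\omega=1$ for every choice of the $s_i$, and $\omega\ll\HH^1$ whenever the attractor is strongly separated.
\end{example}

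\begin{example}
Neither of the two assumptions in Theorem \ref{thm:main}(1) can simply be removed. The carpets in the second part of Corollary \ref{cor:carpet} are dominated and have $\dim^*\omega<1$. Every cylinder of the product of two middle thirds Cantor sets projects onto an interval along the diagonal, but this set is not dominated, and $\dim^*\omega<1$ by \cite{Carleson}.
\end{example}

\begin{remark}
Two cases are not decided here. I do not know whether Theorem \ref{thm:main}(2) holds when overlapping cylinders have different directions, although the dimension is still $1$ in that case. I also do not know the dimension of harmonic measure for a general self-affine set without the projection condition. There, Theorem \ref{thm:char} reduces the question of whether it equals $1$ to estimating $\delta_R$.
\end{remark}

\end{document}
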